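\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb{R})}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\sys}{sys}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{definition}{Definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\title{Affine Manifolds and the Third Lyapunov Exponent in Every Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Eierlegende Wollmilchsau is known to generate the only orbit closure in genus three with a zero Lyapunov exponent. We prove that in every genus $g\geq 3$, the third exponent of the Kontsevich-Zorich cocycle is positive on every orbit closure except those of the Eierlegende Wollmilchsau and the Ornithorynque. We also prove that the Forni subspace of an orbit closure in genus $g$ has dimension at most $4g/3+2$. The integer bound that results is attained whenever $g\equiv 4\pmod 6$.
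\end{abstract}

\tableofcontents

\section{Introduction}

Let $1=\lambda_1>\lambda_2\geq\dots\geq\lambda_g\geq0$ be the non-negative Lyapunov exponents of the Kontsevich-Zorich cocycle over an $\SL$-orbit closure of genus $g$ translation surfaces. For strata they are all positive \cite{For02}. At the other extreme are the Teichm\"uller curves
\begin{equation}\label{cyclic}
y^N=x(x-1)(x-t),\qquad \omega=dx/y^{N/2},
\end{equation}
with $N=4$, the Eierlegende Wollmilchsau in genus three, and $N=6$, the Ornithorynque in genus four. Both have $\lambda_2=0$ \cite{For06,FMZ11}. No other orbit closure does, by work of M\"oller \cite{Mol}, Aulicino \cite{AulDeg} and Aulicino-Norton \cite{AN}. The last step of that classification is a large computer search in genus five.

Less is known about $\lambda_3$. Using \cite{BHM}, Aulicino \cite[Thm.~1.2]{Aul} proved that an orbit closure in genus three with $\lambda_2>\lambda_3=0$ is one of at most finitely many Teichm\"uller curves in the principal stratum. Aulicino, Benirschke and Norton \cite{ABN} then showed that there are none. In higher genus, Apisa \cite{Api} excluded orbit closures of rank two, and the formula of Eskin, Kontsevich and Zorich \cite{EKZ} excludes large $g$. This paper settles all remaining cases.

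\begin{theorem}\label{Main}
Let $\cM$ be an $\SL$-orbit closure of Abelian differentials in genus $g\geq3$. Then $\lambda_3=0$ if and only if $\cM$ is generated by the Eierlegende Wollmilchsau or by the Ornithorynque.
\end{theorem}

The proof does not use the classifications above, and it uses no computer. There is no such finite list for $\lambda_4$. Cyclic triple covers of tori branched over three points form an affine manifold in genus four containing infinitely many Teichm\"uller curves. The non-trivial eigenspaces in cohomology have odd dimension, hence unbalanced signature, and so $\lambda_4=0$.

The zero exponents in Theorem \ref{Main} come from the Forni subspace $F$, on which the cocycle is isometric. Our second result determines how large this subspace can be.

\begin{theorem}\label{Bound}
For every orbit closure in genus $g\geq2$,
$$\lambda_1+\dots+\lambda_g\leq\frac{g+1}{2}-\frac{\dim_\bR F}{4},\qquad\text{and}\qquad \dim_\bR F\leq\frac{4g}{3}+2.$$
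If $g\equiv4\pmod 6$, then the largest possible value of $\dim_\bR F$ is exactly $(4g+2)/3$.
\end{theorem}

The earlier bounds for $\dim F$ known to us are asymptotic to $5g/3$ \cite{EKZ,Xiao}. For Teichm\"uller curves, the first inequality without its last term is due to Yu and Zuo \cite{YZ}. Both theorems point to the following problem.

\begin{question}
Does every orbit closure in genus $g$ have at least $(g-1)/3$ positive exponents?
\end{question}

We do not answer it in general. Theorem \ref{Main} gives a positive answer for $g\leq10$. Theorem \ref{Bound} gives the lower bound $g/3-1$ when all zero exponents come from $F$, but it does not control those that come from indefinite unitary monodromy.

To prove Theorem \ref{Main} we study one cusp. Several starting points come from earlier work. The vanishing of $F$ on cylinders and the division into cylinder configurations are from \cite{Aul}. The description of $F$ by differentials on the degenerate surface, and its use to forbid transverse cylinders, are from \cite{ABN}. Plumbing expansions \cite{HN} and estimates on lengths of saddle connections were applied to zero exponents in \cite{AN,ABN}. The new step is to expand the \emph{primitive} of a differential in $F$ in the exact flat coordinates of the cusp. Each coefficient is then a meromorphic function with prescribed poles, and the existence of the first few coefficients restricts the degenerate surface in any genus. For Theorem \ref{Bound} we combine the relation between slopes and orders of vanishing from \cite{YZ} with multiplication of differentials.

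\section{Outline of Results}

We fix terminology and deduce Theorem \ref{Main} from Theorems \ref{Configs} and \ref{Exclude}, which are proved in Sections \ref{CuspSect}--\ref{ThetaSect}. Section \ref{BoundSect} proves Theorem \ref{Bound} and is independent of those sections.

\subsection{Preliminaries}

\noindent\textbf{Affine Manifolds:} An orbit closure $\cM$ is an affine manifold with an ergodic invariant probability measure \cite{EM,EMM}. Let $T$ be the image of its tangent bundle in absolute cohomology. The rank of $\cM$ is half the dimension of $T$, and the Galois conjugates of $T$ are independent flat subbundles, one for each embedding of the field of definition $\mathbf k(\cM)$ \cite{WrField}. If $\mathbf k(\cM)=\bQ$, then square-tiled surfaces are dense in $\cM$.

\medskip
\noindent\textbf{Forni Subspace:} This is the largest flat subbundle $F\subset H^1_\bR$ with bounded monodromy. It is symplectic, and $F\otimes\bC=F^{1,0}\oplus\overline{F^{1,0}}$, where $F^{1,0}$ is flat and consists of classes of holomorphic forms \cite{AEM,Fil16}. A \emph{Forni differential} is a flat section of $F^{1,0}$ over a Teichm\"uller disc. It is a family of holomorphic forms with constant periods. Its period on the core curve of any cylinder is zero \cite[Lem.~4.4]{Aul}.

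\medskip
\noindent\textbf{Zero Exponents:} By \cite{Fil17}, $T$ and its conjugates have no zero exponents. Moreover, an irreducible piece of the cocycle that has both zero and non-zero exponents has monodromy of type $\mathrm{SU}(p,q)$ or $\mathrm{SO}^*(2n)$. After passing to a finite cover, such a piece carries a flat complex structure, so its exponents have even multiplicity.

\medskip
\noindent\textbf{Degenerate Surfaces:} Pinch the cylinders of a horizontally periodic surface. The components of the normalization are called \emph{parts}, and each cylinder gives two points on the parts, its \emph{ends}. The dual graph has no separating edge, and a part with only two ends has positive genus. The first Betti number $b$ of the dual graph is the dimension of the span of the core curves. The genera of the parts add up to $g-b$. Since $F$ is symplectic and vanishes on core curves, $\dim F\leq2(g-b)$.

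\begin{definition}
A horizontally periodic surface in $\cM$ is \emph{saturated} if $\dim F=2(g-b)$.
\end{definition}

\subsection{Orbit Closures with at Most Two Positive Exponents}

\begin{theorem}\label{Configs}
A saturated surface with $g\geq3$ and $b\leq2$ has exactly two parts, and it has one of the following configurations.
\begin{itemize}
\item[1)] The parts are joined by two cylinders of equal modulus, and there is no other cylinder.
\item[2)] The parts are joined by two cylinders of equal modulus, and a third cylinder joins one part to itself.
\item[3)] The parts are joined by three cylinders.
\end{itemize}
\end{theorem}

\begin{theorem}\label{Exclude}
Consider saturated surfaces with $g\geq3$.
\begin{itemize}
\item[(i)] A surface in Configuration 1) lies in the $\mathrm{GL}_2^+(\bR)$-orbit of the Eierlegende Wollmilchsau or of the Ornithorynque.
\item[(ii)] Configuration 2) does not occur on a Teichm\"uller curve.
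\item[(iii)] Configuration 3) does not occur.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{Main}]
Suppose that $\cM$ has $k\leq2$ positive exponents. Since $\lambda_1$ is simple, no irreducible piece has both zero and non-zero exponents. Hence $\dim F=2(g-k)$ and $\rk(\cM)\cdot[\mathbf k(\cM):\bQ]\leq k$.

Suppose first that $\mathbf k(\cM)\neq\bQ$, so that $k=2$ and $\cM$ has rank one. On any periodic surface the ratios of circumferences generate $\mathbf k(\cM)$ \cite[Thm.~1.9]{WrCyl}. So every periodic surface has $b=2$, is saturated, and is in Configuration 2). By (ii), $\cM$ is not a Teichm\"uller curve. By \cite[Thm.~3.3]{Aul}, some periodic surface then admits a non-trivial change of cylinder heights within $\cM$ that fixes absolute periods. In Configuration 2) such a change raises one of the two homologous cylinders and lowers the other. This contradicts the equality of their moduli.

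So $\mathbf k(\cM)=\bQ$. Arithmetic Teichm\"uller curves are dense in $\cM$ and their Forni subspaces contain $F$, so we may assume that $\cM$ is such a curve. If $k=1$, then every periodic direction is saturated with $b=1$, and (i) applies.

If $k=2$, let $W$ be the rank two complement of $T\oplus F$. Its monodromy is Zariski dense in $\mathrm{SL}_2$, and it has multiplicity one. A Galois conjugate of $W$ contained in $F\otimes\bC$ would have monodromy dense in $\mathrm{SU}(2)$, and would therefore have even multiplicity in the real bundle $F$. So $W$ is defined over $\bQ$. It is the cohomology of a non-isotrivial family of elliptic curves, whose $j$-invariant has a pole at some cusp. At that cusp the multitwist acts non-trivially on $W$. This is impossible if $b=1$, for then the common class of the core curves is dual to an element of $T$. Thus there is a saturated surface with $b=2$, contrary to (ii) and (iii).
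\end{proof}

\section{Forni Differentials near a Cusp}\label{CuspSect}

Fix a horizontally periodic surface. The saddle connections form a graph on each part. Its complement is a union of discs $|x_p|<1$, called \emph{faces}, one for each end $p$. After multiplying $\omega$ by a constant, we have $\omega=w_p\,dx_p/x_p$, where $w_p$ is the circumference of the cylinder up to sign. The two ends $p,p'$ of a cylinder $e$ have opposite signs. The Teichm\"uller disc is given by the plumbing
$$x_px_{p'}=\gamma_e\,q^{\mu_e},\qquad q^\mu=e^{2\pi i\mu\tau},\quad \operatorname{Im}\tau>0,$$
where $\mu_e$ is the modulus of $e$ and $|\gamma_e|=1$.

Put $\theta_p=\arg(x_p)/2\pi$. A vertical trajectory crosses $e$ according to
\begin{equation}\label{cross}
\theta_p+\theta_{p'}\equiv\mu_e\operatorname{Re}\tau+\text{const}\pmod 1.
\end{equation}
Along a saddle connection, $w_p\,d\theta_p$ is the same for the two adjacent faces. We write $f_n(p)$ for the coefficient of $x_p^n$ in a function $f$.

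\begin{lemma}\label{Wave}
A primitive of a Forni differential $\alpha$ has an expansion $u=\sum_\lambda q^\lambda u^\lambda$ on the parts, where $\lambda$ runs over the non-negative integer combinations of the moduli. It has the following properties.
\begin{itemize}
\item[(a)] The form $\alpha^0=du^0$ is holomorphic on every part, and the periods of $\alpha$ are the corresponding sums of integrals of $\alpha^0$. The map $\alpha\mapsto\alpha^0$ is injective. On a saturated surface, every collection of holomorphic forms on the parts occurs.
\item[(b)] For $\lambda>0$, $u^\lambda$ is a single valued meromorphic function on each part, with poles only at ends. For the two ends of a cylinder $e$,
$$u^\lambda_0(p')=u^\lambda_0(p),\qquad u^\lambda_{-n}(p')=\gamma_e^n\,u_n^{\lambda-n\mu_e}(p)\quad(n\geq1).$$
\end{itemize}
\end{lemma}

\begin{proof}
Regard the $t_e=x_px_{p'}$ as independent variables. Choose $A$-cycles on the parts. There is a unique holomorphic section of the relative dualizing sheaf with the same $A$-periods as $\alpha$ and with zero periods on the core curves. It restricts to $\alpha$ on the Teichm\"uller disc. In the annulus of $e$, its primitive is
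$$\sum_{n\geq0}a_nx_p^n+\sum_{n\geq1}a_n'x_{p'}^n,$$
with coefficients holomorphic in the $t_e$. Substituting $t_e=\gamma_eq^{\mu_e}$ gives the expansion and the relations in (b). The periods do not depend on $\tau$, so only $u^0$ contributes to them. The last assertion of (a) is a dimension count.
\end{proof}

We may add a global constant to each $u^\lambda$. We say that $\alpha$ is \emph{supported} on a part $P$ if $\alpha^0$ vanishes on the other parts. Let $\mu$ be the least modulus of a cylinder with an end on $P$. Then (b) shows that $u^\lambda$ is constant for $0<\lambda<\mu$.

\begin{lemma}\label{Once}
On the Teichm\"uller disc of a saturated surface, no closed regular trajectory crosses the graph of a part of positive genus exactly once. In particular, no saddle connection of such a part lies on both the top and the bottom of one cylinder.
\end{lemma}

\begin{proof}
The trajectory would give a path between two distinct ends on which every holomorphic form of the part has zero integral. This contradicts Abel's theorem.
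\end{proof}

For functions with poles only at ends, put
$$\langle f,h\rangle=\sum_p\sum_{n\geq1}n\,f_n(p)\,h_{-n}(p).$$
This pairing is symmetric, by the residue theorem for $f\,dh$.

\begin{lemma}\label{Orth}
Let $\alpha,\tilde\alpha$ be supported on a part $P$ that is not joined to itself. Suppose that the moduli of the cylinders at $P$ are multiples of $\mu$. Let $U_j,\tilde U_j$ be the restrictions of $u^{j\mu},\tilde u^{j\mu}$ to the other parts.
\begin{itemize}
\item[(a)] $\langle U_1,\tilde U_1\rangle=0$.
\item[(b)] In Configuration 3), $\langle U_1,\tilde U_2\rangle+\langle U_2,\tilde U_1\rangle=0$.
\item[(c)] In Configuration 3), if $U_1$ is constant, then $\langle U_2,U_2\rangle=0$.
\end{itemize}
\end{lemma}

\begin{proof}
The residue theorem for $u^{j\mu}\tilde\alpha^0$ on $P$ reads
$$\sum_{p\in P}\sum_{n\geq1}n\,\gamma_e^n\,\tilde u^0_n(p)\,u_n^{j\mu-n\mu_e}(p')=0.$$
The numbers $\gamma_e^n\tilde u^0_n(p)$ with $n\mu_e=\mu$ are the polar coefficients of $\tilde U_1$. In Configuration 3), those with $n\mu_e=2\mu$ are the polar coefficients of $\tilde U_2$, because $\tilde u^\mu$ is constant on $P$. Take $j=2,3,4$.
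\end{proof}

\begin{lemma}\label{Jensen}
Let $h$ be a meromorphic function on a part, all of whose zeros and poles are ends or zeros of $\omega$. Let $h^*(p)$ be its leading coefficient in $x_p$. Then $\sum_pw_p\log|h^*(p)|=0$.
\end{lemma}

\begin{proof}
By Jensen's formula, $\log|h^*(p)|$ is the mean of $\log|h|$ on $|x_p|=1$. In the weighted sum, each saddle connection occurs twice with opposite signs.
\end{proof}

Lemmas \ref{Wave} and \ref{Orth} remain valid if the $x_p$ and $\gamma_e$ are rescaled by non-zero constants. Lemma \ref{Jensen} will always be applied in the original coordinates.

\section{Cylinder Configurations}

From now on the surface is saturated, $g\geq3$ and $b\leq2$. The dual graph is a subdivision of a circle, a figure eight, or a theta graph.

\begin{lemma}\label{Bivalent}
Suppose that there are at least two parts and that a part $D$ has only two ends. Then both of its cylinders lead to the same part $C$, and they have the same modulus.

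Denote their ends on $C$ by $p_1,p_2$, and the other ends on $C$, if any, by $p_3,p_4$. There are functions $Z$ on $C$ and $Z_D$ on $D$ of degree two, with poles at the ends of these two cylinders, and $Z(p_3)=Z(p_4)$. The associated involutions $\iota$ negate $\omega$. In coordinates exchanged by $\iota$, the two gluing constants satisfy $\gamma_2=-\gamma_1$.
\end{lemma}

\begin{proof}
Take $\alpha$ supported on $D$ with $\alpha^0$ non-zero at both ends, and let $\mu$ be the smaller of the two moduli. Then $u^\mu$ has one or two simple poles in all. Suppose that some part $E$ carries exactly one. Then $E$ is a sphere, $u^\mu$ is injective on it, and $E$ has at least three ends.

In a figure eight, $E$ is the central vertex. The parts on the other loop carry no pole, so Lemma \ref{Wave}(b) forces equal values at two ends of $E$, a contradiction.

In a theta graph, the distinct values of $u^\mu$ at two ends of $E$ are transmitted to the other trivalent part $E'$. So $E'$ carries the second pole and is also a sphere. Identify $E$ with $E'$ by matching ends. This negates $\omega$, so it preserves the coordinates up to rotation, and it identifies the two restrictions $f$ of $u^\mu$. Put the pole at $s=\infty$ and the other ends at $s=0,1$. For some $\epsilon\neq0,1$, the function $1/x$ is proportional to
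$$s^{1-\epsilon}(s-1)^\epsilon=s-\epsilon-\frac{\epsilon(1-\epsilon)}{2s}+\cdots.$$
Thus $\langle U_1,U_1\rangle=2f_1f_{-1}\neq0$, contrary to Lemma \ref{Orth}(a).

Hence both poles lie on one part $C$, and the graph is a circle or a figure eight. The function $Z=u^\mu|_C$ has degree two and $Z(p_3)=Z(p_4)$. It is unique up to affine maps, since otherwise a combination would have a single pole, which was just excluded. So the ratio of the values of $\alpha^0$ at the two ends of $D$ does not depend on $\alpha$. Riemann-Roch then gives $Z_D$. On each part, $\omega+\iota^*\omega$ is holomorphic and invariant, hence zero. Finally $\alpha^0$ is odd and $Z$ is even, so $\gamma_2=-\gamma_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Configs}]
If there is only one part, then some saddle connection lies on the top and bottom of one cylinder. Indeed, otherwise there would be two homologous cylinders and two parts. This contradicts Lemma \ref{Once}.

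By Lemma \ref{Bivalent}, it remains to exclude a figure eight with a part $D$ on one loop and a part $D'$ on the other. Let $\mu,\mu'$ be the moduli on the two loops. Both loops give the same involution of $C$, by the uniqueness of $Z$. Take $\alpha$ supported on $D$ with $u^\mu=Z$ on $C$. This function is even and unramified at $p_3,p_4$, and the two gluing constants there are opposite. So $u^{\mu+\mu'}$ has a non-zero odd polar part of order one on $D'$. But every function on $D'$ with at most simple poles at the two ends is even.
\end{proof}

\section{Configurations 1) and 2)}

Keep the notation of Lemma \ref{Bivalent}. Normalize the two homologous cylinders to have circumference and modulus one. In Configuration 2), call the third cylinder $A$, let $w$ be its circumference and $\nu$ its modulus, and put $\zeta=Z(p_3)$. In Configuration 1), put $\nu=\infty$.

\subsection{First Consequences}

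Let $x,y$ be the coordinates on $C,D$ at the first cylinder, rotated so that $\gamma_1=1$. Even and odd functions will be recorded by their expansions in these coordinates. Normalize
$$Z=x^{-1}+c_1x+c_2x^2+\cdots,\qquad Z_D=y^{-1}+d_1y+d_2y^2+\cdots.$$
Lemma \ref{Wave}(b) becomes the following rule.
\begin{quote}
A term $x^m$ of $u^\lambda$ on $C$ gives the polar term $y^{-m}$ of $u^{\lambda+m}$ on $D$, with the same coefficient. Its parity changes exactly when $m$ is odd. The same holds from $D$ to $C$. Passing through $A$ preserves parity.
\end{quote}

Let $V$ be the space of odd differentials on $C$ with at most simple poles at $p_3,p_4$ and no other poles. Its dimension $n$ is the genus of $C$ in Configuration 1), and one more in Configuration 2). There is a monic polynomial $N$ of degree $n$, with $N(\zeta)\neq0$, such that $V$ consists of the forms
$$\beta=\frac{R(Z)}{N(Z)}\,\omega,\qquad \deg R<n.$$
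The roots of $N$ are the values of $Z$ at the zeros of $\omega$. There is a similar polynomial $N_D$ for $D$. Choose the sign of $\omega$ so that $\omega=dx/x$. Write $R/N=\sum_{j\geq1}b_jZ^{-j}$ and $\beta=d\sum v_mx^m$, so that
$$\sum mv_mx^m=\sum b_jZ^{-j}.$$
The numbers $b_1,\dots,b_n$ are coordinates on $V$. In Configuration 2), put $\partial\beta=(R/N)'(\zeta)$.

Let $f$ be the odd part of some $u^\lambda$ on $C$, with $\lambda>0$. Its constant terms at $p_3,p_4$ are both equal and opposite, so they vanish. If $f$ has at most simple poles there, the residue theorem gives
\begin{equation}\label{res}
\sum_{m\geq1}mv_mf_{-m}+\kappa\,f_{-1}(p_3)\,\partial\beta=0\qquad(\beta\in V),
\end{equation}
where $\kappa\neq0$ is a constant. The last term is absent in Configuration 1).

\begin{lemma}\label{Elliptic}
We have $c_1=0$, and in Configuration 1) also $d_1=0$. After possibly exchanging $C$ and $D$ in Configuration 1), the part $D$ has genus one and $N_D=Z_D$. The odd function $Y=-yZ_D\,dZ_D/dy$ satisfies
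\begin{equation}\label{quartic}
\begin{aligned}
Y&=y^{-2}-d_2y-(2d_3+d_1^2)y^2+\cdots,\\
Y^2&=Z_D^4-4d_1Z_D^2-6d_2Z_D-8d_3.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha$ be supported on $D$, with $u^0=\sum u_my^m$. On $C$ we have $u^1=u_1Z$. On $D$, the function $u^2$ has the odd polar part $u_1c_1/y$, so $c_1=0$. Configuration 1) is symmetric in $C$ and $D$.

On $C$, the odd part of $u^2$ has polar part $u_2/x^2$. It is regular at $p_3$, since whatever has passed through $A$ at this order is even. By \eqref{res}, $u_2b_2=0$ for all $\alpha$ and all $\beta\in V$. Now $b_2$ vanishes on $V$ only if $n=1$ and $N=Z$. Likewise, $u_2$ always vanishes only if $D$ has genus one and $N_D=Z_D$. In that case $Y^2$ is a quartic in $Z_D$, and comparing expansions gives \eqref{quartic}.

It remains to exclude $n=1$, $N=Z$ in Configuration 2). The same computation on $C$ gives $\omega=\pm Z\,dZ/\sqrt{Z^4-6c_2Z-8c_3}$, where the quartic has the double root $\zeta\neq0$. Rescale $Z$ so that $\zeta=1$. Then the quartic is $(Z-1)^2S$ with $S=Z^2+2Z+3$. The odd harmonic function $\operatorname{Re}\int\omega$ is, up to sign,
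$$\log\left|\frac{Z+1+\sqrt S}{\sqrt2}\right|-\frac1{\sqrt6}\log\left|\frac{2Z+4+\sqrt{6S}}{\sqrt2\,(Z-1)}\right|.$$
It vanishes on the graph of $C$, and so it must vanish at the zero $Z=0$ of $\omega$. Its value there is
$$\tfrac12\log(2+\sqrt3)-\tfrac1{\sqrt6}\log(3+2\sqrt2)=0.658\ldots-0.719\ldots\neq0.\qedhere$$
\end{proof}

The graph of $D$ modulo $\iota$ is a star with three or four legs. Each leg lifts to one saddle connection. Let $a\geq1/4$ be the length of the longest one. If $d_1=d_3=0$, then \eqref{quartic} gives, after rotating the coordinates,
\begin{equation}\label{star}
Z_D=y^{-1}(1+y^3)^{2/3},\qquad a=1/3.
\end{equation}

\subsection{Transverse Trajectories}

Let $\Gamma$ be the graph of $C$ modulo $\iota$. It is a tree in Configuration 1) and has one cycle in Configuration 2). Its vertices, other than leaves, are the roots of $N$. A root of multiplicity $m$ has valence $2m+2$ or $2m+1$.

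Parametrize the boundary of the outer face of $\Gamma$ by $\theta\in\bR/\bZ$. A point of an edge with the outer face on both sides gives two parameters $\theta<\theta'<\theta+1$. We call them a \emph{chord} of length $\theta'-\theta$. The \emph{perimeter} of a subtree is the length of the arc that it occupies. A \emph{leg} is an edge ending in a leaf.

In Configuration 2), an edge inside the cycle gives a saddle connection on both the top and the bottom of $A$. If $C$ has positive genus, Lemma \ref{Once} forbids this. Otherwise it gives a simple cylinder in another direction. On a Teichm\"uller curve that direction is periodic. It has $b=2$, because when $b=1$ each boundary of a cylinder has at least three saddle connections. By Theorem \ref{Exclude}(iii), which is proved independently in Section \ref{ThetaSect}, it is again in Configuration 2). The simple cylinder must then be $A$. So in proving (ii), \emph{we assume that no edge lies inside the cycle}. We parametrize the cycle by arc length $r\in\bR/w\bZ$, increasing with $\theta$.

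\begin{lemma}\label{Chords}
Put $I=(\frac12-a,\frac12+a)$.
\begin{itemize}
\item[(a)] No chord has length in $I$. In particular, every leg has perimeter at most $\frac12-a$.
\item[(b)] Consider pairs $\theta,\theta'\in\bR$ in the interiors of edges of the cycle, with $\theta'-\theta\in I$. Let $r,r'\in\bR$ be the corresponding parameters. Then the set of values of
$$\Sigma=(r+r')/w+k(\theta+\theta'),\qquad k=\nu/2,$$
contains no interval of length greater than one.
\end{itemize}
\end{lemma}

\begin{proof}
The longest saddle connection of $D$ joins the points $\varphi+\epsilon$ and $\varphi-\epsilon$ of its two faces, where $\varphi$ is fixed and $|\epsilon|<a/2$. By \eqref{cross} and $\gamma_2=-\gamma_1$, the vertical trajectory through such a point meets the faces of $p_1,p_2$ at $\theta,\theta'$ with
$$\theta'-\theta=\tfrac12+2\epsilon,\qquad \operatorname{Re}\tau\equiv\tfrac12(\theta+\theta')+\text{const}\pmod1.$$
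Every pair with $\theta'-\theta\in I$ arises for some $\tau$. If the pair is a chord, the trajectory closes. If both points are on the cycle, the trajectory enters $A$ at the angles $-r/w$ and $-r'/w$, up to constants. By \eqref{cross}, it closes when $\Sigma$ lies in a certain class modulo one. A closed trajectory of either kind crosses the graph of $D$ once, contrary to Lemma \ref{Once}.
\end{proof}

\begin{lemma}\label{Small}
In Configuration 2), if $n\leq2$, then $N=(Z-z)^2$ for some $z$, and $a<1/3$.
\end{lemma}

\begin{proof}
Put $K=k+1/w$, so that $Kw>1$. Suppose that the cycle has one vertex and $w\geq1-2a$. Pairs with $\theta'-\theta$ slightly larger than $\frac12-a$ give an interval of values of $\Sigma$ of length $K(2w-1+2a)\geq Kw$. This contradicts Lemma \ref{Chords}(b).

If $N$ has a double root and $a\geq1/3$, then there is one vertex and there are at most four legs, each of perimeter at most $1/6$. So $w\geq1/3\geq1-2a$, which is impossible. We may therefore assume that $N$ has simple roots, so all valences are at most four.

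\medskip
\noindent\textit{One vertex on the cycle.} At most two subtrees hang from this vertex. If each has perimeter at most $\frac12-a$, then $w\geq2a\geq1-2a$, which is impossible. So one of them consists of an edge leading to a second vertex with at most three legs. Lemma \ref{Chords}(a), applied to that edge, shows that these legs have total perimeter at least $\frac12+a$. Hence $a=1/4$, and there are three consecutive legs of perimeter $1/4$.

Rotate $x$ so that they are the quarter circles centered at $i,-1,-i$. The function $Z_0=x^{-1}(1+x^4)^{1/2}$ maps the disc onto the complement of a cross, and it folds these three arcs just as $Z$ does. So $\Phi=Z\circ Z_0^{-1}$ extends to a univalent function on the complement of the fourth arm. Since $c_1=0$, we have $\Phi(Z_0)=Z_0+O(Z_0^{-2})$. Let $m+\eta+\rho^2/\eta$ be the Joukowski map from $|\eta|>\rho$ onto the complement of that arm. Composing it with $\Phi$ does not change these three terms. By the area theorem, $\Phi$ omits a set of area zero. But it omits the inside of the cycle.

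\medskip
\noindent\textit{Two vertices on the cycle.} Let $T_1,T_2\leq1/2$ be the total perimeters of the legs at the two vertices. Let the edges of the cycle occupy
$$E_1=(0,\ell_1),\qquad E_2=(\ell_1+T_1,\ w+T_1),$$
with lengths $\ell_1\geq\ell_2$. Thus $w=\ell_1+\ell_2=1-T_1-T_2$. Put $L_i=\max(0,\frac14-T_i-\ell_2)$. We use only pairs with $\frac14<\theta'-\theta<\frac34$.

For $\theta\in E_1$ and $\theta'\in E_2$, we have $\Sigma=K(r+r')+kT_1$. The admissible pairs $(r,r')$ form a non-empty convex set whose closure contains $(L_2,\ell_1)$ and $(\ell_1-L_1,w)$. So $\Sigma$ covers
$$J=\big(K(\ell_1+L_2)+kT_1,\ K(\ell_1+w-L_1)+kT_1\big).$$
If $\ell_1>1/4$, pairs with both points in $E_1$ cover $J'=(K/4,\ K(2\ell_1-\frac14))$.

If $L_1=L_2=0$, then $|J|=Kw>1$. If both are positive, then $\ell_1-\ell_2>1/2$ and $|J'|>Kw$. By symmetry, the remaining case is $L_1>0=L_2$. Here $T_1<\frac14<w$ and $\ell_1-\frac14\geq L_1$. If $KL_1<kw$, then $|J|>1$. Otherwise $kT_1<kw\leq K(\ell_1-\frac14)$, so $J$ meets $J'$, and their union has length at least $K(w+\ell_1-\frac14-L_1)\geq Kw$. Every case contradicts Lemma \ref{Chords}(b).
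\end{proof}

\subsection{Higher Order Terms}

Since $c_1=0$, we have
\begin{equation}\label{vb}
mv_m=b_m\ \ (m\leq3),\qquad 4v_4=b_4-c_2b_1,\qquad 5v_5=b_5-2c_2b_2-c_3b_1.
\end{equation}

\begin{lemma}\label{Divides}
If $d_1=0$, $d_2\neq0$ and $\nu\geq4$, then $N$ divides $Z^3-9c_2$.
\end{lemma}

\begin{proof}
Take $\alpha$ supported on $D$ with $\alpha^0=Z_D^{-1}dy/y$, so that $u^0=y-\frac14d_2y^4+\cdots$. Up to constants, $u^1=Z$ on $C$ and $u^3=c_2Z_D^2=c_2(y^{-2}+2d_2y+\cdots)$ on $D$. All other terms of positive order less than four are constant. So on $C$, $u^4$ has the odd polar part $d_2(-\frac14x^{-4}+2c_2x^{-1})$. By \eqref{res} and \eqref{vb}, $b_4=9c_2b_1$ on $V$. This says that $(Z^3-9c_2)R/N$ has no residue at infinity whenever $\deg R<n$.
\end{proof}

Now let $\beta\in V$ be holomorphic. Expand the Forni differential supported on $C$ that has this limit, and call its coefficients $v^\lambda$. The first pole at $p_3$ appears at order $\nu$. It is odd and simple, with coefficient proportional to $\partial\beta$. So \eqref{res} gives, for $0<\lambda\leq\nu$ and all $\tilde\beta\in V$,
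\begin{equation}\label{Pi}
\Pi_\lambda(\beta,\tilde\beta)=
\begin{cases}0,&\lambda<\nu,\\ \kappa'\,\partial\beta\,\partial\tilde\beta,&\lambda=\nu.\end{cases}
\end{equation}
Here $\kappa'\neq0$, and $\Pi_\lambda$ is the sum in \eqref{res}, which comes from the poles at $p_1,p_2$.

\begin{lemma}\label{Forms}
Let $\lambda\leq\nu$. Then $\Pi_\lambda=0$ unless $\lambda$ is an integer at least two, and $\Pi_2=d_1b_1\tilde b_1$. If $d_1=0$, then $\Pi_3=0$ and
$$\Pi_4=d_3\,(b_1\tilde b_3-b_2\tilde b_2+b_3\tilde b_1).$$
In the case \eqref{star}, $\Pi_5=0$ and
$$\Pi_6=\tfrac13b_3\tilde b_3-3c_2(b_1\tilde b_2+b_2\tilde b_1)+2c_3b_1\tilde b_1.$$
\end{lemma}

\begin{proof}
We work up to constants. On $D$ we have $v^1=v_1Z_D$ and $v^2=v_2Y$. So $v^2$ has the odd polar part $d_1v_1/x$ on $C$, which gives $\Pi_2$.

Let $d_1=0$. Then $v^2$ is constant on $C$, and $v^3=v_3Z_D^3$ on $D$. On $C$, $v^3=d_2(v_1Z^2-v_2Z)$ is even, and $v^4$ has the odd polar part
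$$d_3(v_1x^{-3}-2v_2x^{-2}+3v_3x^{-1}).$$
This gives $\Pi_3$ and $\Pi_4$.

In the case \eqref{star}, we have $Z_D^3=y^{-3}+2+y^3$ and
\begin{align*}
Z_D&=y^{-1}+\tfrac23y^2-\tfrac19y^5+\cdots,& Y&=y^{-2}-\tfrac23y-\tfrac49y^4+\cdots,\\
Z_D^2&=y^{-2}+\tfrac43y+\cdots,& Z_D^2Y&=y^{-4}+\tfrac23y^{-1}-\tfrac{10}9y^2+\cdots,
\end{align*}
while $Z_D^5-\frac{10}3Z_D^2=y^{-5}-\frac59y+\cdots$. The rule gives, on $D$,
$$v^4=v_4Z_D^2Y,\qquad v^5=v_5(Z_D^5-\tfrac{10}3Z_D^2)+\tfrac23(2c_3v_1-c_2v_2)Z_D^2.$$
On $C$, neither $v^4$ nor $v^5$ has a pole at $p_1$, and $v^6$ has the odd polar part
$$-\tfrac19v_1x^{-5}-\tfrac49v_2x^{-4}+v_3x^{-3}-\tfrac{10}9v_4x^{-2}+\big(\tfrac89(2c_3v_1-c_2v_2)-\tfrac59v_5\big)x^{-1}.$$
By Lemma \ref{Divides} and \eqref{vb}, $v_4=2c_2b_1$ and $5v_5=7c_2b_2-c_3b_1$ throughout $V$. Substituting in \eqref{res} gives $\Pi_6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Exclude}(i)]
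Here $d_1=0$, and every $\Pi_\lambda$ vanishes on $V$.

Suppose $d_3\neq0$. Then $\Pi_4=0$ forces $n=1$, since $b_1,\dots,b_n$ are independent. So $\Gamma$ is a star with at most four legs, each of perimeter at most $\frac12-a\leq\frac14$. Hence both $C$ and $D$ have four equal legs.

Suppose $d_3=0$, so that $a=1/3$. Lemma \ref{Divides} gives $n\leq3$, and $\Pi_6=0$ gives $n\leq2$. By Lemma \ref{Chords}(a), the centroid of the tree $\Gamma$ is a vertex at which every branch has perimeter at most $1/6$. So $n=2$, and $\Gamma$ has six equal legs.

These data determine $C$ and $D$, and $\gamma_2=-\gamma_1$ determines the gluing up to a shear. So there is at most one orbit in genus three, at most one in genus four, and no other. The Eierlegende Wollmilchsau and the Ornithorynque are saturated with $b=1$, so they generate these two orbits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Exclude}(ii)]
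By Lemma \ref{Small}, $n\geq2$. So there is a holomorphic $\beta$ with $\partial\beta\neq0$, and \eqref{Pi} shows that $\Pi_\nu\neq0$. Note that $\partial\beta=0$ when $(Z-\zeta)^2$ divides $R$.

\medskip
\noindent\textit{Case $d_1\neq0$.} Then $\nu=2$, and $\partial$ is a non-zero multiple of $b_1$ on $V$. If $n\geq3$, this fails for $R=Z-\zeta$. If $n=2$, then $R=1$ gives $N'(\zeta)=0$. Since $N=(Z-z)^2$, this contradicts $N(\zeta)\neq0$.

\medskip
\noindent\textit{Case $d_1=d_3=0$.} Then $\nu\geq6$ and $a=1/3$. Lemmas \ref{Small} and \ref{Divides} give $N=Z^3-9c_2$. For $R=(Z-\zeta)^2$ we have $\Pi_6(\beta,\cdot)=0$. The coefficient of $\tilde b_2$ gives $c_2=0$, and that of $\tilde b_3$ gives $0=b_3=\zeta^2$. Again $N(\zeta)=0$.

\medskip
\noindent\textit{Case $d_1=0$, $d_3\neq0$.} Then $\nu\geq4$. If $n\geq3$, the choices $R=(Z-\zeta)^2Z^{n-3}$ and $\tilde R=Z^{n-3}$ violate \eqref{Pi} at $\lambda=4$. So $N=(Z-z)^2$. Put $\delta=z-\zeta\neq0$, $R=Z-\zeta$ and $\tilde R=Z-z+\delta/2$. Then $\partial\tilde\beta=0$, so
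$$0=\Pi_4/d_3=z^2+\tfrac32z\delta-\tfrac12\delta^2.$$
Thus $z\neq0$, and Lemma \ref{Divides} forces $d_2=0$. We finish by showing that $z=0$.

Now $D$ is the curve $Y^2=Z_D^4-8d_3$. Its free involution $(Z_D,Y)\mapsto(-Z_D,-Y)$ exchanges the two ends and changes the sign of their coordinates. Together with $\iota$ on $C$, it defines an involution $j$ of every surface in the Teichm\"uller disc, with $j^*\omega=-\omega$. The quotient has genus one. The Forni differential $\alpha$ of Lemma \ref{Divides} is invariant under $j$, and it identifies the quotient with a fixed torus $E$. The zeros of $\omega$ form two $j$-orbits, which give distinct points $z_1,z_2\in E$. Their difference is a holomorphic map
$$\phi\colon B\to E\setminus\{0\},$$
where $B$ is a finite cover of the Teichm\"uller curve. At our cusp, $u^1=Z$ on $C$ and $u^1=0$ on $D$, so $\phi=\text{const}+zq+o(q)$.

By Lemma \ref{Wave}, $\phi$ extends over every cusp of $B$. At any cusp, the quotient of the degenerate surface by $j$ has arithmetic genus one, and $\alpha^0\neq0$ descends to it. So it is a copy of $E$ with trees of spheres attached. The quadratic differential $\omega^2$ has a pole on $E$, hence a zero there. This zero is $z_1$ or $z_2$, and it is not a node. The other of these two points lies elsewhere on $E$, or on a tree, which collapses to a node. Thus the extension of $\phi$ still omits $0$. It is therefore constant, and $z=0$.
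\end{proof}

\section{Configuration 3)}\label{ThetaSect}

Call the parts $P,Q$ and their genera $g_P,g_Q$. One cylinder is \emph{wide}, and we normalize its circumference to be one. The two \emph{narrow} cylinders have circumferences $\epsilon_1+\epsilon_2=1$. Let $w_e$ denote the three residues of $\omega$ on either part. Then
$$H=\sum_ew_e\log|w_e|=\pm(\epsilon_1\log\epsilon_1+\epsilon_2\log\epsilon_2)\neq0.$$

\begin{lemma}\label{Window}
The ratio of the wide modulus to the $i$th narrow modulus is a rational number $m_i/m_i'$, written in lowest terms. Put $\kappa_i=m_i+m_i'\epsilon_i$. Then $g_P,g_Q\geq1$ and
$$\kappa_1+\kappa_2\leq\Big(\frac1{4g_P+2}+\frac1{4g_Q+2}\Big)^{-1}.$$
\end{lemma}

\begin{proof}
Every saddle connection lies between the wide face and a narrow face. Let $n_i$ and $n_i'$ count those on the $i$th narrow face of $P$ and of $Q$. By Lemma \ref{Once}, no vertical trajectory closes after crossing the wide cylinder and the $i$th narrow cylinder once each. If the ratio of moduli were irrational, \eqref{cross} would produce such a trajectory by density.

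Put $S=m_i\theta_i-m_i'\theta_{\rm wide}$ on $P$, and define $S'$ likewise on $Q$. By \eqref{cross}, two points lie on such a trajectory for some $\tau$ exactly when $S+S'$ is in a certain class modulo one. Along a saddle connection, $dS=\kappa_i\,d\theta_i$. Using the longest saddle connections, we get
$$\kappa_i\,(1/n_i+1/n_i')\leq1.$$
In particular $n_i,n_i'\geq2$, so neither part is a sphere, since a sphere with three ends has only two saddle connections. The orders of the zeros on $P$ add up to $2g_P+1$, so $n_1+n_2\leq4g_P+2$, and similarly for $Q$. Finally, $(1/n+1/n')^{-1}$ is increasing and superadditive.
\end{proof}

Normalize the least modulus to be one. If $\alpha$ is supported on $P$ and non-zero at all three ends, then $u^1$ has a simple pole on $Q$ for each cylinder of modulus one. So there are at least two such cylinders.

\subsection{Three Equal Moduli}

Let $\alpha,\beta$ be supported on $P,Q$, with primitives $u,v$. The residue theorem for $u^1\beta^0$ gives
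\begin{equation}\label{first}
\sum_e\gamma_e\,u^0_1(e)\,v^0_1(e)=0.
\end{equation}

\begin{lemma}
If the three moduli are equal, then $P$ and $Q$ do not both have genus one.
\end{lemma}

\begin{proof}
Otherwise $\kappa_1+\kappa_2=3$ gives equality throughout the proof of Lemma \ref{Window}. Thus $n_i=n_i'=2+2\epsilon_i$, which forces $n_i=3$ and $\epsilon_i=1/2$. All saddle connections have the same length, and $S$ maps each of them onto a half circle. For fixed $i$, the three half circles of $P$ avoid the same half circle coming from $Q$, so they coincide.

Adding $1/3$ to every $\theta$ therefore preserves the gluing of the faces of $P$. So $P$ is a cyclic triple cover of the sphere, branched at its ends. It is the curve $Y^3=1-s^2$ with $\omega$ proportional to $dY/Y$. Up to rotation, the coordinate is $Y$ at the narrow ends and $Y^{-1/2}$ at the wide end. The form $dY/s$ has absolute values $1,1,2$ at the ends. The same holds on $Q$. The terms of \eqref{first} then have absolute values $1,1,4$, which is impossible.
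\end{proof}

\begin{lemma}
The three moduli are not all equal.
\end{lemma}

\begin{proof}
Suppose that they are, and that $g_Q\geq2$. The canonical map of $Q$ has degree at most two, so the vectors $(v^0_1(e))_e$ span at least a plane. By \eqref{first}, $g_P=1$ and they span exactly a plane. Fix $\alpha$, and rescale the coordinates $x$ on $P$ and $y$ on $Q$ so that $u^0_1(e)=\gamma_e=1$. The plane is now $W=\{r\in\bC^3:\sum r_e=0\}$. Let $w\in W$ be the vector of residues on $P$. Put $(Jr)_e=r_{e+1}-r_{e+2}$, with indices modulo three. Then $w$ and $Jw$ are orthogonal for the standard bilinear form, and $J^2=-3$ on $W$.

\medskip
\noindent\textit{The part $P$.} Take $\beta$ with $(v^0_1(e))_e=r$. Since $v^1$ is constant on $Q$, its restriction $\ell_r$ to $P$ can be normalized to have zero constant terms. By Lemma \ref{Orth}(a), the linear coefficient of $\ell_r$ is the same at all ends. So
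$$\ell_r=r_ex^{-1}+L(r)x+(Gr)_ex^2+\cdots,\qquad \alpha^0=(1+A_ex+B_ex^2+\cdots)\,dx,$$
with $L$ and $G$ linear in $r$. The residues of $\ell_r^2\alpha^0$ give $\sum r_e^2A_e=0$ on $W$, so $A_e=0$. Hence $\omega/\alpha^0=\ell_w$ and $L(w)=-w_eB_e$. The residues of $\ell_r^3\alpha^0$ give
$$3L(r)\sum r_e^2+\sum r_e^3B_e=0.$$
Taking $r=w$ yields $L(w)=0$. So $B_e=0$ and $L=0$.

For $r=(1,-1,0)$, the function $\ell_r$ has two simple poles and a double zero at the third end. The product of the three functions obtained by cyclic permutation is a constant $-\delta\neq0$. Therefore $(Gr)_e=\frac\delta2(Jr)_e+\sigma_er_e$ for some numbers $\sigma_e$. The residues of $\ell_r^3\omega$ give $\sum w_er_e^2(Gr)_e=0$. The permutations of $(1,-1,0)$ show that $w_e\sigma_e-\frac\delta6(Jw)_e$ is independent of $e$. The choice $r=w$ shows that it is zero, because $\sum w_e^3(Jw)_e=0$ and $\sum w_e^3\neq0$. Thus
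\begin{equation}\label{G}
Gw=\tfrac23\delta\,Jw,\qquad w\cdot G(Jw)=-\delta\,w\cdot w\neq0.
\end{equation}

\medskip
\noindent\textit{The part $Q$.} Let $f=u^1|_Q=y^{-1}+O(y)$. For each $\beta$ put $s=(v^0_2(e))_e$. The residues of $f^2\beta^0$ show that $s\in W$. Lemma \ref{Orth}(b) gives
$$\tilde s\cdot Gr+s\cdot G\tilde r=0.$$
If $g_Q\geq3$, some non-zero holomorphic form vanishes at all three ends. Multiplying it by a power of $f$ gives a form with $\tilde r=0$ and $\tilde s\neq0$. Then $\tilde s$ is orthogonal to $Gw$ and to $G(Jw)$, contrary to \eqref{G}. So $g_Q=2$.

Take $\tilde\beta=\beta$ with $r=w$. Then $s\cdot Jw=0$, so $s=cw$ for some $c$. The form $(f-2c)\beta^0+\omega$ is holomorphic on $Q$ and vanishes at three points, so it is zero. Hence all zeros of $f-2c$ are zeros of $\omega$.

Return to the original coordinates. Lemma \ref{Jensen} for $f-2c$ gives $\sum w_e\log|u^0_1(e)|=0$. The same lemma for $\omega/\alpha^0$ on $P$ gives $\sum w_e\log|u^0_1(e)|=H$. This is a contradiction.
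\end{proof}

\subsection{Two Equal Moduli}

\begin{proof}[Proof of Theorem \ref{Exclude}(iii)]
It remains to treat two cylinders, labeled $+$ and $-$, of modulus one, and a cylinder labeled $0$ of modulus $k>1$. If $k$ were not an integer, $u^k$ would have a single simple pole on $Q$. So $k\geq2$ is an integer. In Lemma \ref{Window},
\begin{equation}\label{kap}
\kappa_1+\kappa_2=\begin{cases}2k+1,&\text{if $0$ is wide},\\ 3+(k-1)\epsilon,&\text{if $0$ is narrow with circumference $\epsilon$}.\end{cases}
\end{equation}
This exceeds three, so we may assume that $g_P\geq2$.

The first order terms give a function $Z$ of degree two on each part. It has poles at the ends $\pm$ and zero constant terms at all three ends. In particular it vanishes at the end $0$. Let $\iota$ be the associated involutions. Rescale the coordinates at $\pm$ so that $Z$ has leading coefficient one. Up to second order they are then exchanged by $\iota$. Holomorphic forms are odd, so we can arrange that $\gamma_\pm=\pm1$.

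Take $\alpha$ supported on $P$ with $u^0=\pm x^2+\cdots$ at the ends $\pm$. Then $u^1$ is constant. The function $\phi=u^2|_Q$ has polar parts $\pm y^{-2}$ at $\pm$, at most a simple pole at $0$, and zero constant terms.

If $k\geq3$, then $\phi$ is regular at $0$. Its odd part has only two double poles, so $g_Q=1$. If $k=2$, then $g_P\leq2$. Otherwise some holomorphic form would vanish to order two at $\pm$ and not at $0$, and it would produce a function on $Q$ with one simple pole. Likewise $g_Q\leq2$. Two cases remain.

\medskip
\noindent\textit{Case $k=2$ and $g_P=g_Q=2$.} The zeros of $\alpha^0$ are the ends $\pm$. Let $\beta^0$ be the corresponding form on $Q$. In the original coordinates, let $a_ex^{n_e}$ and $b_ey^{n_e}$ be the leading terms of their primitives, where $(n_+,n_-,n_0)=(2,2,1)$. Lemma \ref{Jensen} for $\alpha^0/\omega$ and $\beta^0/\omega$ gives
$$\sum w_e\log|n_ea_e|=\sum w_e\log|n_eb_e|=H.$$
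The residues of $\phi\beta^0$ have absolute values $n_e|a_eb_e|$. Those at $+$ and $-$ are equal, so the three residues are proportional to $(1,1,-2)$. Hence $n_e^2|a_eb_e|$ is independent of $e$. Adding the two sums gives $2H=0$, a contradiction.

\medskip
\noindent\textit{Case $g_Q=1$.} The bound in Lemma \ref{Window} is less than $6$, and it equals $15/4$ if $k=2$. By \eqref{kap}, the cylinder $0$ is narrow, and $\epsilon\leq3/4$ if $k=2$. Scale $\omega$ on $Q$ so that
$$w_\pm=\rho\pm1,\qquad w_0=-2\rho,\qquad 0<|\rho|<1.$$
Since $\epsilon=2|\rho|/(1+|\rho|)$, we have $|\rho|\leq3/5$ if $k=2$.

On $Q$ write $Z=y^{-1}+c_1^\pm y+c_2^\pm y^2+\cdots$. Lemma \ref{Orth}(a) gives $c_1^++c_1^-=0$. The residues of $Z^2\omega$ give $w_+c_1^++w_-c_1^-=0$. So $c_1^\pm=0$, and $Z\phi=\pm Z^3+O(1)$ at the ends $\pm$. This function has no other pole, and it vanishes at $\iota(0)$. Hence $Z\phi=Y+Y_0$, where $Y_0$ is a constant, $Y$ is odd, and
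$$Y^2=S(Z)=Z^6+s_3Z^3+s_2Z^2+s_1Z+Y_0^2.$$
Since $Q$ has genus one, $S$ has a multiple root $z$ such that $Y/(Z-z)$ has poles only at $\pm$. Splitting $\omega$ into even and odd parts gives
$$-\omega=\rho\,\frac{dZ}Z+\frac{R(Z)\,dZ}{ZY},$$
where $R$ is a monic cubic with $R(z)=0$. The relation $Z=y^{-1}+O(y^2)$ gives $R=Z^3+R(0)$. If $Y_0\neq0$, then regularity at $\iota(0)$ gives $R(0)=\rho Y_0$. If $Y_0=0$, then either $z=0$ or the end $0$ is a branch point, and in both cases $R(0)=0$. Thus $R=Z^3+\rho Y_0$ and $z^3=-\rho Y_0$.

Expanding $dy/y=\omega/w_\pm$ and $\phi=(Y+Y_0)/Z$, we find
\begin{align*}
3c_2^\pm&=\frac{\rho Y_0-s_3/2}{1\pm\rho},&\phi_1(\pm)&=Y_0\pm(2c_2^\pm+s_3/2),\\
4c_3^\pm&=\frac{-s_2/2}{1\pm\rho},&\phi_2(\pm)&=\pm(2c_3^\pm+s_2/2).
\end{align*}
Lemma \ref{Orth}(b) gives $0=\langle\phi,Z\rangle=\phi_1(+)+\phi_1(-)$, that is,
\begin{equation}\label{s3}
\rho s_3=(5\rho^2-3)Y_0.
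\end{equation}
Let $K_e$ be the constant term of $\phi^2$ at the end $e$. Then $K_\pm=s_2-s_2/(2\pm2\rho)$, and the residues of $\phi^2\omega$ give $K_0=s_2$. If $k\geq3$, then $K_0=0$. If $k=2$, Lemma \ref{Orth}(c) gives
$$0=\langle\phi,\phi\rangle=K_++K_-+\tfrac12K_0=s_2\Big(\frac52-\frac1{1-\rho^2}\Big),$$
and the bracket is positive because $|\rho|\leq3/5$. In both cases $s_2=0$. Now \eqref{s3} yields
$$0=zS'(z)-S(z)=5z^6+2s_3z^3-Y_0^2=5(1-\rho^2)Y_0^2.$$
So $Y_0=s_3=z=0$, and then $s_1=S'(0)=0$. Thus $Y=\pm Z^3$, which is absurd because $Y$ is odd.
\end{proof}

\section{The Dimension of the Forni Subspace}\label{BoundSect}

Let $\cM$ be any orbit closure. It need not contain a Teichm\"uller curve, so we define degrees by integrating curvature along Teichm\"uller discs.

Consider unit area surfaces in $\cM$ equipped with a level structure, labeled zeros and an orthonormal basis of $F^{1,0}$. The group $\SL$ acts on this compact extension of $\cM$ by parallel transport. Fix an ergodic invariant probability measure over that of $\cM$.

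A \emph{subbundle} of the Hodge bundle $\mathcal E=H^{1,0}$ will mean a measurable family of subspaces that is a holomorphic subbundle along almost every disc. Let $\Theta_S$ be the curvature of $\det S$ along the discs, normalized so that the line $L=\bC\omega$ has curvature one. Put $\deg S=\int\Theta_S$. By \cite{For02,FMZ14}, and since curvature decreases in subbundles,
$$\Theta_S\leq\rk S,\qquad \deg\mathcal E=\Lambda:=\lambda_1+\dots+\lambda_g.$$
Let $\sys$ be the length of the shortest saddle connection. Then $\log\sys$ is integrable \cite{EMa}. Call a section or a bundle map \emph{tempered} if its norm is at most $C\sys^{-C}$ for some $C$.

\begin{lemma}\label{Positive}
Let $\mathcal N$ be a Hermitian holomorphic line bundle along the discs, whose curvature $\Theta$ has integrable positive part. If $\mathcal N$ has a measurable tempered section $\sigma$ that is holomorphic and not identically zero on almost every disc, then $\int\Theta\geq0$.
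\end{lemma}

\begin{proof}
Otherwise there is an integrable $\Theta'\geq\Theta$ with negative integral. Let $G_R\geq0$ be the suitably normalized Green function of the hyperbolic disc of radius $R$. Its total mass $c_R$ tends to infinity. Let $A_R$ denote the average over the boundary circle. Jensen's formula gives
$$c_R^{-1}\big(A_R\log\|\sigma\|-\log\|\sigma\|\big)\geq-c_R^{-1}\int G_R\,\Theta'.$$
The measure is invariant and $\log^+\|\sigma\|$ is integrable, so the positive part of the left side tends to zero in measure. The right side is an average of translates of $-\Theta'$. It is therefore uniformly integrable in $R$, with a fixed positive mean. This is a contradiction.
\end{proof}

Let $D_k\leq k$ be the supremum of the degrees of subbundles of rank $k$, and put
$$\varphi(t)=\max_{0\leq k\leq g}(D_k-kt).$$
For all but finitely many $t\in(0,1)$, the maximum is attained at a single rank $h(t)=-\varphi'(t)$. This rank is positive, since $\deg L=1$. As $\varphi(0)\geq\Lambda$ and $\varphi(1)=0$,
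\begin{equation}\label{int}
\Lambda\leq\int_0^1h(t)\,dt.
\end{equation}
Choose a subbundle $S_t$ of rank $h(t)$ whose degree is close enough to $D_{h(t)}$. Then every proper subbundle $S\subset S_t$ satisfies
\begin{equation}\label{slope}
\deg S_t-\deg S>t\,(\rk S_t-\rk S).
\end{equation}

\begin{lemma}\label{Product}
If $\alpha\in S_t$ and $\beta\in S_{1-t}$, then $\alpha\beta/\omega$ is holomorphic and orthogonal to $F^{1,0}$.
\end{lemma}

\begin{proof}
Let $z$ be a zero of $\omega$ of order $m$. The leading coefficient of $\omega$ identifies $L$ with $(T_z^*)^{m+1}$, which gives $T_z^*$ a metric of curvature $1/(m+1)$. Let $j$ be the least order at $z$ of a form in $S_t$. By ergodicity it is almost everywhere constant. Taking the coefficient of order $j$ gives a non-zero holomorphic map $S_t\to(T_z^*)^{j+1}$. It is tempered, by Cauchy's estimate in the cone of radius $\sys/2$ about $z$. Apply Lemma \ref{Positive} to the induced map on the quotient by its kernel. With \eqref{slope}, this gives $(j+1)/(m+1)>t$.

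In the same way, the least order $j'$ in $S_{1-t}$ satisfies $(j'+1)/(m+1)>1-t$. Hence $j+j'\geq m$, and $\alpha\beta/\omega$ is holomorphic.

Let $\eta$ belong to the chosen flat basis of $F^{1,0}$. The formula
$$(\alpha,\beta)\mapsto\Big(\int\frac{\alpha\beta}{\omega}\wedge\overline\eta\Big)\,\omega$$
defines a pairing $S_t\otimes S_{1-t}\to L$. It is holomorphic because the class of $\overline\eta$ is flat. It is tempered, by the mean value inequality away from the zeros and the maximum principle near them. Suppose that it has generic rank $k>0$, with kernels $S\subset S_t$ and $S'\subset S_{1-t}$. Lemma \ref{Positive}, applied to its determinant on the two quotients, gives
$$k\geq(\deg S_t-\deg S)+(\deg S_{1-t}-\deg S').$$
By \eqref{slope} the right side exceeds $tk+(1-t)k$. So the pairing is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Bound}]
Put $d=g-\frac12\dim_\bR F$. The products of two non-zero finite dimensional spaces of meromorphic functions, of dimensions $h$ and $h'$, span a space of dimension at least $h+h'-1$. This follows by comparing orders of vanishing at a point. Lemma \ref{Product} therefore gives
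$$h(t)+h(1-t)\leq d+1.$$
By \eqref{int}, $\Lambda\leq(d+1)/2$, which is the first inequality.

Let $m_i$ be the orders of the zeros. The formula of \cite{EKZ} applies to every orbit closure by \cite{AMY}, and it gives
$$\Lambda\geq\frac1{12}\sum_i\frac{m_i(m_i+2)}{m_i+1}>\frac{g-1}6.$$
Hence $g\leq3d+3$, which is the second inequality. If $g\equiv4\pmod6$, integrality improves it to $\dim_\bR F\leq(4g+2)/3$.

To see that this value is attained, take $N=g+2$ in \eqref{cyclic}. This is a family of square-tiled cyclic covers of genus $g$ \cite{FMZ11}. Its holomorphic forms are $x^jdx/y^k$ with $0<k<N$ and $0\leq j<3k/N-1$. There are none for $k\leq N/3$. So the eigenspaces of cohomology with $k\geq2N/3$ are of pure type $(1,0)$, and they lie in $F^{1,0}$. Their total dimension is $1+2(N/3-1)=(2g+1)/3$.
\end{proof}

\end{document}
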